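\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\e}{\varepsilon}

\DeclareMathOperator{\girth}{girth}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}

\begin{document}
\title{Girth in random Cayley graphs of $PGL(2,p)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Let $G$ be $PGL(2,p)$ or $PSL(2,p)$. We show that the Cayley graph of
  $G$ on $k$ random elements almost surely has girth
  $\big(\frac23+O(\frac1{\log k})\big)\log_{2k-1}|G|$. The estimate is
  uniform enough to give the asymptotic value of the girth when the
  degree tends to infinity, however slowly.
  \par
  For every fixed $k\ge2$ we raise the constant $\frac13$ in the lower
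  bound of Gamburd, Hoory, Shahshahani, Shalev and Vir\'ag to $\frac49$.
  For every $k\ge3$ we prove their conjectured upper bound for these
  groups.
\end{abstract}

\maketitle

\section{Introduction}

The girth of a graph is the length of its shortest cycle.

Choose elements $g_1,\dots,g_k$ of a finite group $G$ uniformly and
independently, where $k\ge2$. We write $\girth_k(G)$ for the length of
the shortest non-empty reduced word $w$ with $w(g_1,\dots,g_k)=1$. When
this number is at least $3$, the Cayley graph of $G$ on
$g_1^{\pm1},\dots,g_k^{\pm1}$ is $2k$-regular and $\girth_k(G)$ is its
girth. Put
$$
\gamma_k(G)=\frac{\girth_k(G)}{\log_{2k-1}|G|}\;.
$$
Counting the vertices of a ball gives the Moore bound
$\gamma_k(G)\le2+o(1)$. If words were trivial independently, each with
probability $1/|G|$, then $\gamma_k(G)$ would be close to $1$. We say
that an event holds almost surely if its probability tends to $1$ as
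$|G|\to\infty$.

Gamburd, Hoory, Shahshahani, Shalev and Vir\'ag \cite{GHSSV} studied
three classes of groups and left the first order asymptotics of the
girth as an open problem in all of them. Here are two of their
predictions.

\begin{conj}[\cite{GHSSV}]\label{conj}\leavevmode
  \begin{enumerate}[a)]
  \item For fixed $k$ and any sequence of groups $G$ we have
    $\gamma_k(G)\le1+o(1)$ almost surely.
  \item There is a constant $c$ with $\frac13<c<1$ such that almost
    surely $\gamma_2\big(PGL(2,p)\big)=c+o(1)$.
  \end{enumerate}
\end{conj}

They proved that $\gamma_k(G)\ge\frac13-o(1)$ almost surely for
$PGL(2,p)$, $PSL(2,p)$ and $SL(2,p)$, together with an analogue for
each Lie type. Bourgain and Gamburd \cite{BG} used this to show that
random Cayley graphs of $SL(2,p)$ are expanders. Later work treats
symmetric groups \cite{Eb} and classical groups of unbounded rank
\cite{LS}. For $PGL(2,p)$ we know of no improvement on either of the
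constants $\frac13$ and $2$.

Our main result identifies the constant in large degree.

\begin{thm}\label{main}
  There is an absolute constant $C$ with the following property. Let
  $G$ be $PGL(2,p)$ or $PSL(2,p)$, $p$ a prime. Then almost surely,
  uniformly for $3\le k\le\sqrt p$,
  $$
  \frac{2\log p}{\log(Ck)}-C\log\log p\;\le\;\girth_k(G)\;\le\;
  \frac{2\log p}{\log(2k-3)}+C\log\log p\;.
  $$
  In particular, if $k\to\infty$ and $\log k=o(\log p/\log\log p)$, then
  almost surely
  $$
  \girth_k(G)=\Big(\frac23+o(1)\Big)\log_{2k-1}|G|\;.
  $$
\end{thm}

This solves the problem of first order asymptotics for these groups
when the degree grows, and the growth may be arbitrarily slow. For
fixed $k\ge3$ the upper bound gives
$\gamma_k(G)\le\frac23\cdot\frac{\log5}{\log3}+o(1)<0.98$, so
Conjecture~\ref{conj}a) holds for these groups with room to spare.

The constant $C$ is large, and for small $k$ a different argument gives
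a better lower bound.

\begin{thm}\label{fixed}
  Fix $k\ge2$ and let $G$ be $PGL(2,p)$ or $PSL(2,p)$. Then almost
  surely $\gamma_k(G)\ge\frac49-o(1)$.
\end{thm}

Thus the lower inequality predicted in Conjecture~\ref{conj}b) holds. We
do not prove that $\gamma_k(G)$ converges for a fixed $k$, and our upper
bound does not cover $k=2$, so the rest of b) remains open.

Both lower bounds will be proved over all finite fields $\F_q$. They
also hold for $SL(2,q)$, since a relation there is a relation in
$PSL(2,q)$.

\section{Results on words}

The bound $\frac13$ comes from the fact that each non-trivial word is
trivial with probability at most about $1/q$. A word comes near this
bound only if it is trivial along a hypersurface in $PGL(2)^k$. We shall
count such words and such hypersurfaces.

Let $\F$ be an algebraically closed field. Our letters are
$a\in\{\pm1,\dots,\pm k\}$, the inverse of $a$ being $-a$. Let $R$ be the
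polynomial ring over $\F$ in the $3k$ variables $x_a$ and $z_a=z_{-a}$.
Put
$$
M_a=\begin{pmatrix}x_a&z_a-x_ax_{-a}\\1&-x_{-a}\end{pmatrix},
\qquad\text{acting by}\qquad
\zeta\mapsto x_a+\frac{z_a}{\zeta-x_{-a}}\;.
$$
Then $\det M_a=-z_a$ and $M_aM_{-a}=z_aI$. For a word $w=a_1\cdots a_n$
put $M_w=M_{a_1}\cdots M_{a_n}$. Its entries have total degree at most
$2n$, and degree at most $n$ in each variable. If all $z_a$ are set to
$0$, the lower left entry $(M_w)_{21}$ becomes
$\prod_{i<n}(x_{a_{i+1}}-x_{-a_i})$. Hence
\begin{equation}\label{nonzero}
  (M_w)_{21}\ne0\quad\text{for every non-empty reduced word }w.
\end{equation}

Let $f\in R$ be irreducible and not proportional to any $z_a$. We say
that $f$ \emph{kills} $w$ if $M_w$ is scalar modulo $f$. A non-empty
reduced word is \emph{degenerate} if some such $f$ kills it. Let $H(n)$
be the number of polynomials $f$, up to scalars, which kill some
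non-empty reduced word of length at most $n$.

\begin{thm}\label{words}
  The number of degenerate words of length $n$ is at most
  $C_0^n(2k)^{n/2+3}$, where $C_0$ is an absolute constant.
\end{thm}

The exponent $n/2$ cannot be lowered. Indeed, if $u$ is cyclically
reduced, then $\tr M_u$ stays non-constant when all $z_a$ are set to
$0$, and each of its irreducible factors kills $u^2$.

\begin{thm}\label{hyper}
  For fixed $k\ge2$ we have $H(2m)=O_k\big(m^2(2k-1)^{3m/2}\big)$.
\end{thm}

A related result has been announced by Becker, Breuillard and Varj\'u
(see \cite{BrG}). Over $\mathbb C$, and assuming the generalised Riemann
hypothesis, they find the dimension of the variety of Zariski dense
solutions of a random relation. For the girth we need to know how many
words are exceptional, and we need this in positive characteristic.

Theorems~\ref{words} and~\ref{hyper} are proved in the last two
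sections. We first derive the lower bounds from them.

\begin{proof}[Proof of Theorem~\ref{fixed} and of the lower bound in
  Theorem~\ref{main}]
  Let $G$ be $PGL(2,q)$ or $PSL(2,q)$, let $k\le\sqrt q$, and let $\F$ be
  the algebraic closure of $\F_q$. The probability that some $g_i$ fixes
  $\infty$ is less than $k/q$. Condition on the event that none does.
  Then $g_i$ is the value of $M_i$ at a random point: the $x_a$ are
  uniform in $\F_q$, and $z_i=y_i$ (for $PGL$) or $z_i=-y_i^2$ (for
  $PSL$) with $y_i$ uniform in $\F_q^*$. The admissible points $(x,y)$
  make up at least half of $\F_q^{3k}$.

  An affine variety of dimension $d$ and degree $D$ has at most $Dq^d$
  points with coordinates in $\F_q$. The substitution for $z_i$ at most
  doubles degrees and, being a finite map, preserves codimension.
  Therefore
  \begin{equation}\label{SZ}
    \Pr(h=0)\le\frac{8n}q\;,\qquad
    \Pr(h=h'=0)\le\frac{32n^2}{q^2}
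  \end{equation}
  whenever $h\ne0$ and $h'$ are coprime elements of $R$ of degree at most
  $2n$.

  Let $w$ be a non-empty reduced word of length at most $n$. Divide
  $(M_w)_{21}$, $(M_w)_{12}$ and $(M_w)_{11}-(M_w)_{22}$ by their greatest
  common divisor. The first quotient is non-zero by \eqref{nonzero}, and
  it is coprime to some $\F$-linear combination of the other two. If
  $w(g_1,\dots,g_k)=1$, then either all three quotients vanish at our
  point, or some polynomial which kills $w$ does. There are at most
  $2(2k-1)^n$ words $w$. So, without the conditioning,
  $$
  \Pr\big(\girth_k(G)\le n\big)\le
  \frac kq+\frac{8nH(n)}q+\frac{64n^2(2k-1)^n}{q^2}\;.
  $$

  For fixed $k$ and $\e>0$, Theorem~\ref{hyper} shows that the right side
  tends to $0$ if $n\le(\frac43-\e)\log_{2k-1}q$. Since
  $\log|G|\sim3\log q$, this proves Theorem~\ref{fixed}.

  A word of length $n$ is killed by at most $2n$ polynomials. Hence
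  Theorem~\ref{words} gives $H(n)\le(C_1k)^{n/2+3}$ with an absolute
  constant $C_1\ge2$. If $C_2$ is a large constant, the right side
  therefore tends to $0$, uniformly in $k$, for
  $n\le2\log q/\log(C_1k)-C_2\log\log q$.
\end{proof}

\section{An upper bound from expanders}

The short relation will be the square of a word whose value is an
involution. To produce it we need slightly more than $p$ distinct values
of short words. These are supplied by the following theorem
\cite[Theorem 3]{BG}, which rests on Helfgott's growth theorem \cite{He}.
It is stated in \cite{BG} for $SL(2,p)$, and passes to $PSL(2,p)$ by
lifting the generators.

\begin{thm}[Bourgain, Gamburd]\label{BGthm}
  For each $\kappa>0$ there is $\e>0$ such that the following holds for
  all large primes $p$. Suppose that $h_1,h_2$ generate $PSL(2,p)$ and
  satisfy no relation of length at most $\kappa\log p$. Put
  $S=\{h_1^{\pm1},h_2^{\pm1}\}$. Then $|X\cup SX|\ge(1+\e)|X|$ for every
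  subset $X$ containing at most half of the group.
\end{thm}

\begin{proof}[Proof of the upper bound in Theorem~\ref{main}]
  Put $m=\lceil\log_{2k-3}p\rceil$, and fix $p$ different reduced words of
  length $m$ in the first $k-1$ generators. Given that no $g_i$ fixes
  $\infty$, two of them take the same value with probability at most
  $16m/p$, by \eqref{nonzero} and \eqref{SZ}. So almost surely at most
  $p\log^2p$ ordered pairs of these words have equal values. By the
  Cauchy--Schwarz inequality they then take at least $p/\log^2p$ values.

  By Theorem~\ref{fixed}, the elements $g_1^2,g_2^2$ of $PSL(2,p)$ almost
  surely satisfy no relation of length at most $\frac12\log_3p$. For large
  $p$ they then generate $PSL(2,p)$, because its proper subgroups are
  metabelian or of order at most $60$. Apply Theorem~\ref{BGthm}
  $O(\log\log p)$ times, separately in each coset of $PSL(2,p)$. We obtain
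  a set $V\subset G$ with $|V|\ge p\log p$, which depends only on
  $g_1,\dots,g_{k-1}$ and consists of values of words of length at most
  $m+O(\log\log p)$ in these elements.

  Fix $V$. Let $g$ be uniform in $PGL(2,p)$, and let $X$ be the number of
  $v\in V$ with $\tr(gv)=0$. The group has $p^3-p$ elements, and $p^2$ of
  them have trace zero. Thus $\E X\ge|V|/p\ge\log p$. For $v\ne v'$ the
  equations $\tr(gv)=\tr(gv')=0$ define a line in the projective space of
  matrices, so they hold with probability at most
  $(p+1)/(p^3-p)=1/\big(p(p-1)\big)$. It follows that
  $$
  \Pr(X=0)\le\frac{\E X^2-(\E X)^2}{(\E X)^2}
  \le\frac1{\log p}+\frac1{p-1}\;.
  $$
  If $g$ is uniform in $PSL(2,p)$, this probability at most doubles.

  So almost surely $(g_kv)^2=1$ for some $v\in V$. This relation is
  non-trivial, since the last generator has exponent sum $2$ in it. Its
  length is at most $2m+O(\log\log p)$.
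\end{proof}

\section{Methods: words on curves}

The following notation is used in both remaining proofs. For
$0\ne h\in R$ let $\nu(h)$ be the least degree in $z_1,\dots,z_k$ of a
monomial of $h$. Extend the valuation $\nu$ to an algebraic closure
$\Omega$ of the fraction field of $R$. The residues $\bar x_a$ are
algebraically independent over $\F$.

Suppose that an irreducible $f\in R$ involves the variable $t$. Let
$K\subset\Omega$ be the algebraic closure of the field generated over
$\F$ by the other $3k-1$ variables, and choose a root $t_f\in K$ of
$f\in K[t]$. By Gauss's lemma, an element of $R$ vanishes at $t=t_f$
exactly when $f$ divides it. In particular $t_f$ determines $f$ up to a
scalar. If $f$ kills $w$, then all $M_a(t_f)$ are invertible and
$M_w(t_f)$ is scalar.

To prove Theorem~\ref{hyper} we attach a point of the plane to each
non-empty reduced word $w$, with coordinates
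$$
P_w=M_w(\infty)=\frac{(M_w)_{11}}{(M_w)_{21}}\;,\qquad
Q_w=P_{w^{-1}}=-\frac{(M_w)_{22}}{(M_w)_{21}}\;.
$$
We show that a curve contains only about the square root of the number
of these points. Estimates of this shape are due to Larsen and Pink
\cite{LP} for finite subgroups, and to Pyber and Szab\'o \cite{PS} and
Breuillard, Green and Tao \cite{BGT} for sets of small tripling. For
balls in a free group a ping-pong argument is available.

\begin{lem}\label{curve}
  Let $0\ne\Psi\in\Omega[P,Q]$ have degree at most $D$. The number of
  non-empty reduced words $w$ of length at most $m$ with
  $\Psi(P_w,Q_w)=0$ is $O_k\big(D(2k-1)^{m/2}\big)$.
\end{lem}

\begin{proof}
  The closed discs $\Delta_a=\{\zeta\in\Omega:\nu(\zeta-x_a)\ge1\}$ are
  pairwise disjoint. The map $M_a$ sends $\infty$, and each $\Delta_b$ with
  $b\ne-a$, into $\Delta_a$. For a reduced word $u=a_1\cdots a_r$ put
  $\Delta_u=M_{a_1\cdots a_{r-1}}\Delta_{a_r}$. By induction this is a
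  closed disc inside $\Delta_{a_1}$, and different words of the same length
  give disjoint discs. If $u$ is a prefix of $w$, then $P_w\in\Delta_u$.

  Write each reduced word of length $\ell\ge2$ as $w=uv^{-1}$ with
  $|u|=\lceil\ell/2\rceil$ and $|v|=\lfloor\ell/2\rfloor$. Then
  $(P_w,Q_w)\in\Delta_u\times\Delta_v$. We count the pairs $(u,v)$ for which
  $\Psi$ has a zero in $\Delta_u\times\Delta_v$.

  Identify both discs with the valuation ring by affine maps, and scale
  $\Psi$ so that it has integral coefficients and non-zero reduction. As
  there is a zero, the reduction is not constant. Suppose that it involves
  the second variable. Then for all $\alpha\in\Delta_u$ outside finitely
  many residue classes, $\Psi(\alpha,\cdot)$ has non-constant reduction, and
  so it is non-zero and has a root in $\Delta_v$. For a given $u$, one
  $\alpha$ serves for all such $v$. Hence there are at most $D$ such $v$.
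  In the same way, for a given $v$ there are at most $D$ words $u$ for
  which the reduction involves the first variable.

  This gives $O_k\big(D(2k-1)^{\ell/2}\big)$ words of length $\ell$, and we
  sum over $\ell$.
\end{proof}

If there were too many hypersurfaces, too many words would lie on one
curve. We find this curve by degree reduction through random sampling,
a method of Guth and Katz \cite{GK1,GK2}.

\begin{proof}[Proof of Theorem~\ref{hyper}]
  It is enough to count the polynomials $f$ which involve a given variable
  $t$. Form a graph whose vertices are the $N\le2(2k-1)^m$ non-empty
  reduced words of length at most $m$. No single letter is degenerate, so
  for each $f$ we can choose one pair of vertices $u\ne v$ such that
  $uv^{-1}$ is reduced and $f$ kills it. Join $u$ and $v$. The matrices
  $M_u(t_f)$ and $M_v(t_f)$ are proportional. By \eqref{nonzero} an edge is
  chosen by at most $2m$ polynomials. Label it with $t_f$ for one of them.
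  Different edges get different labels.

  Let the number of edges be $\delta N>0$. We have to show that
  $\delta=O_k(m\sqrt N)$. Repeatedly deleting vertices of degree less than
  $\delta$ leaves a non-empty subgraph of minimal degree at least $\delta$.
  Let $A$ be its vertex set, and put
  $$
  D=\left\lceil\frac{128m|A|}\delta\right\rceil\le\frac{129m|A|}\delta\;,
  \qquad \pi=\frac{16Dm}\delta\;.
  $$
  If $\pi\ge1$, then $\delta^2=O(m^2N)$ and we are done.

  Otherwise let $S$ contain each element of $A$ independently with
  probability $\pi$. By Chebyshev's inequality, a given vertex of $A$ has at
  most $2Dm$ neighbours in $S$ with probability less than $\frac1{12}$. By
  Markov's inequality we can therefore choose $S$ so that
  $|S|\le2\pi|A|\le D^2/4$, and at least half of the vertices of $A$ have
  more than $2Dm$ neighbours in $S$.

  Consider forms $\Phi$ of degree $D$ in three variables whose coefficients
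  are polynomials in $K[t]$ of degree at most $Dm$. They make up a
  $K$-space of dimension greater than $(2Dm+1)D^2/4$. For each vertex $u$,
  $$
  \Phi_u=\Phi\big((M_u)_{11},-(M_u)_{22},(M_u)_{21}\big)\in K[t]
  $$
  has degree at most $2Dm$. So some $\Phi\ne0$ satisfies $\Phi_v=0$ for all
  $v\in S$. If $u$ is joined to $v\in S$, then $\Phi_u$ vanishes at the label
  of that edge, by homogeneity. Hence $\Phi_u=0$ for at least half of the
  vertices $u\in A$.

  Lemma~\ref{curve}, applied to $\Psi=\Phi(P,Q,1)$, now gives
  $|A|=O_k(D\sqrt N)$. Inserting the bound for $D$ we get
  $\delta=O_k(m\sqrt N)$.
\end{proof}

\section{Methods: words in a tree}

We turn to Theorem~\ref{words}. As in the work of Culler, Morgan and
Shalen \cite{CS,MS}, we use a valuation to make the generic point of a
variety of representations act on a tree. A degenerate word then traces
a closed path, so each of its steps is retraced. Some letters are
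retraced by their own inverses, and half of these determine the rest.
Each remaining letter can be recovered, up to four choices, from a good
enough approximation to $t_f$. The main point is that half of the
remaining letters already provide such an approximation.

\subsection*{The tree}
Let $L$ be a field with a valuation $\nu$, value group $\Q$ and valuation
ring $\cO$. We recall the following facts \cite{MS} (see \cite{Se} for
discrete valuations). The space $PGL(2,L)/PGL(2,\cO)$, with base point $o$
and the invariant metric given by
\begin{equation}\label{dist}
  d(o,go)=\nu(\det g)-2\min_{i,j}\nu(g_{ij}),
\end{equation}
is a $\Q$-tree. Two points $y,y'\ne e$ lie in the same \emph{branch} at $e$
if the segment $[y,y']$ misses $e$, that is, if $d(y,y')<d(y,e)+d(e,y')$.
The branches at $o$ correspond to the points of the projective line over
the residue field, and $PGL(2,\cO)$ permutes them through its reduction.
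If $g$ has entries in $\cO$ and its reduction has rank one, then $go$ lies
in the branch given by the image of that reduction.

Fix a variable $t\in\{x_s,x_{-s},z_s\}$, and let $K$ be as in the previous
section. Call the letters $\pm s$ \emph{special} and all other letters
\emph{regular}. Let $L$ be any valued extension of $K$ with value group
$\Q$. If $a$ is regular, then $M_a$ has entries in $K$, we have
$d(o,M_ao)=1$, and $M_ao$ lies in the branch $\bar x_a$.

\begin{lem}\label{rigid}\leavevmode
  \begin{enumerate}[i)]
  \item Each branch at $o$ contains $M_ao$ for at most one regular $a$.
  \item Let $g\in PGL(2,L)$. There are at most four regular letters $a$ for
    which some regular letter $b$ satisfies the following three conditions:
    $o\in[go,gM_bo]$; the points $M_ao$ and $gM_bo$ lie in the same branch
    at $o$; and either $go\ne o$ or $a\ne b$.
  \end{enumerate}
\end{lem}

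\begin{proof}
  Part i) holds because the $\bar x_a$ are distinct. In ii), suppose first
  that $go\ne o$. Then $M_bo$ lies in the same branch at $o$ as $g^{-1}o$.
  By i) this determines $b$, and then $a$.

  Now let $go=o$. The reduction of $g$ sends $\bar x_b$ to $\bar x_a$. Suppose
  that there are five pairs $(a_i,b_i)$ with distinct $a_i$. The $b_i$ are
  distinct too. The reduction preserves cross-ratios, and the cross-ratio
  of four independent variables depends on each of them. So
  $\{a_i:i\ne l\}=\{b_i:i\ne l\}$ for every $l$. This forces $a_l=b_l$, a
  contradiction.
\end{proof}

\subsection*{The path of a degenerate word}
Let $w=a_1\cdots a_n$ be a degenerate word, killed by a polynomial $f$
which involves $t$. In the tree of $K$ put $o_i=M_{a_1\cdots a_i}(t_f)\,o$.
Since $M_w(t_f)$ is scalar, we may read all indices modulo $n$, and for all
$i<j$ we have
$$
d(o_i,o_j)=d\big(o,M_{a_{i+1}\cdots a_j}(t_f)\,o\big).
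$$

Call the position $i$ regular or special according as $a_i$ is. A regular
position $i$ has a \emph{left end} $o_{i-1}$ and a \emph{right end} $o_i$.
We give definitions and arguments for right ends. Those for left ends
are obtained by passing to $w^{-1}$, which reverses the path.

The \emph{shadow} of the right end of $i$ is the complement of the branch
at $o_i$ which contains $o_{i-1}$. Its \emph{run} is the longest interval
of indices $[i,j]$ such that $o_i,\dots,o_j$ all lie in the shadow. Thus
$i\le j\le i+n-2$. The positions $i,\dots,j+1$ form the \emph{window} of
this end, and $i+1,\dots,j$ are the \emph{interior} positions of the
window. As $o_j$ is in the shadow and $o_{j+1}$ is not,
\begin{equation}\label{return}
  o_i\in[o_j,o_{j+1}],\quad\text{and }o_{i-1},\,o_{j+1}
  \text{ lie in the same branch at }o_i.
\end{equation}
We call the end a \emph{mirror} if $o_j=o_i$ and $a_{j+1}=-a_i$. In that
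case the left end of position $j+1$ has the same shadow and the same run,
and it is a mirror as well.

Given a point $c$ of the tree, call an end \emph{outer} if its shadow does
not contain $c$. The two shadows of a regular position are disjoint, so at
least one of its ends is outer. A regular position is \emph{paired} if one
of its outer ends is a mirror, and \emph{single} otherwise. These three
notions depend on $c$. We say that a position lies in a branch if both of
its ends do.

\begin{lem}\label{centre}
  The point $c$ can be chosen so that no branch at $c$ contains more than
  half of the single positions.
\end{lem}

\begin{proof}
  The points $o_i$ span a finite tree $Y$, whose vertices we take to be the
  $o_i$ and the branch points. Suppose that every vertex has a branch which
  violates the condition, and draw an arrow from the vertex to its
  neighbour in that branch. Some adjacent vertices $c,c'$ then point at each
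  other. Let $B$ be the branch at $c$ containing $c'$, and $B'$ the branch at
  $c'$ containing $c$. No vertex of $Y$ lies in both.

  Consider a regular position in $B'$, with ends $e$ and $e'$. We claim that
  the shadow of $e$ contains both of $c,c'$ or neither. If $e\ne c$, then
  $e\notin[c,c']$, so $c$ and $c'$ lie in the same branch at $e$. If $e=c$,
  then $e'\notin B$, so the shadow contains both points. Hence the position
  is single with respect to $c$ exactly when it is single with respect to
  $c'$. By symmetry the same holds for positions in $B$.

  Let $W$ and $W'$ be the numbers of single positions in $B$ and in $B'$.
  The arrow at $c$ gives $W>(W+W')/2$, and the arrow at $c'$ gives
  $W'>(W+W')/2$. This is impossible.
\end{proof}

Fix such a point $c$. The shadow of an outer end $e$ is the set
$\{y:e\in[c,y]\}$, where $e\ne c$. This has three consequences.
\begin{enumerate}[(A)]
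\item The interior positions of the window of an outer end all lie in one
  branch at $c$, because the shadow does.
\item The runs of two outer ends are nested or disjoint, because their
  shadows are.
\item If a regular position $l$ is interior to the window of an outer end
  $e$, then the run of any outer end of $l$ is a proper subset of the run of
  $e$. Indeed, its shadow lies in the shadow of $e$ and misses the other end
  of $l$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{words}]
  For each degenerate word $w$ of length $n$ choose $f$, $t$, $t_f$ and $c$
  as above. We specify $w$ in four steps and count the possibilities at
  each step.

  \smallskip
  \emph{Step 1: the pattern.} Record $t$, the special positions and their
  letters, which ends are outer, which of these are mirrors, and the runs of
  the outer ends.

  Apart from the runs, there are at most $3k\cdot3^n\cdot9^n$ possibilities.
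  By (B), the cycle of indices can be cut at a place which no run crosses,
  for instance just before a maximal run. There are at most $n$ choices for
  the cut. The runs of the outer right ends have known first indices. By (B)
  they are recovered from the multiset of their last indices by matching
  brackets, and there are at most $4^n$ such multisets. The same holds for
  left ends. So there are at most $3kn\cdot432^n$ patterns.

  The pattern determines the paired and the single positions. Let their
  numbers be $n_1$ and $n_2$, so that $n_1+n_2\le n$.

  \smallskip
  \emph{Step 2: the paired letters.} Join the two extreme positions of the
  window of each outer mirror. This gives a graph on the paired positions
  which is determined by the pattern and has no isolated vertex. Joined
  positions carry inverse letters, so one letter determines all the letters
  of its component. Hence there are at most $(2k)^{n_1/2}$ choices for the
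  paired letters.

  \smallskip
  \emph{Step 3: an approximation to $t_f$.} For each single position select
  an outer end, the right one if possible. Call the windows of these ends
  selected. Let $\cR\subset K$ consist of $0$ and the roots of all non-zero
  entries of the matrices $M_u$, regarded as polynomials in $t$, where $u$
  runs over the subwords of the selected windows. Choose $\tau\in\cR$ for
  which
  $$
  \rho=\nu(t_f-\tau)\in\Q\cup\{\infty\}
  $$
  is largest. Record $\tau$ and $\rho$.

  If $\tau\ne0$, then $\tau$ comes from one of at most $n$ windows. By (A) and
  Lemma~\ref{centre}, at most $n_2/2$ interior positions of that window are
  single. Its other interior letters are known from Steps 1 and 2. So there
  are at most $(2k)^{n_2/2+2}$ choices for the letters of the window. We then
  choose a subword, an entry and a root. Altogether there are at most
  $5n^4(2k)^{n_2/2+2}$ possibilities for $\tau$.

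  There are $O(n^4)$ possibilities for $\rho$. To see this, let $h$ be an
  entry as above with the root $\tau$, or $h=t$ if $\tau=0$. Both $f$ and $h$
  have degree at most $n$ in $t$ and total degree at most $2n$. So $t_f-\tau$
  is a root of the non-zero polynomial $\Res_t\big(f(t+T),h(t)\big)$ in $T$.
  It has degree at most $n^2$, and its coefficients are elements of $R$ of
  degree at most $4n^2$. The valuations of the non-zero coefficients are
  therefore integers in $[0,4n^2]$. At a non-zero root, two non-zero terms
  must have the same valuation. Hence either $\rho=\infty$, or $\rho=r/r'$
  with integers $|r|\le4n^2$ and $1\le r'\le n^2$.

  \smallskip
  \emph{Step 4: the single letters.} From $\tau$ and $\rho$ alone we construct
  a valued field $L\supseteq K$ and a substitute $\theta\in L$ for $t_f$. If
  $\rho=\infty$, take $L=K$ and $\theta=\tau=t_f$. Otherwise take $\theta$
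  transcendental over $K$, and give $L=K(\theta)$ the Gauss valuation
  $$
  \nu\Big(\sum_j\lambda_j(\theta-\tau)^j\Big)
  =\min_j\big(\nu(\lambda_j)+j\rho\big)\qquad(\lambda_j\in K).
  $$
  Every $\tau'\in\cR$ satisfies $\nu(t_f-\tau')\le\rho$, and so
  $$
  \nu(t_f-\tau')=\min\big(\rho,\nu(\tau-\tau')\big)=\nu(\theta-\tau').
  $$

  Let $u$ be a subword of a selected window. Each non-zero entry of $M_u$
  is a constant times a product of factors $t-\tau'$ with $\tau'\in\cR$. The
  same is true of $\det M_u$, because $0\in\cR$. All these polynomials
  therefore have the same valuation at $\theta$ as at $t_f$. By \eqref{dist},
  the distances between the points $o_{i-1},\dots,o_{j+1}$ along a selected
  window do not change when we replace $t_f$ by $\theta$ and pass to the tree
  of $L$. These distances decide whether \eqref{return} holds and whether
  $o_j=o_i$.

  Now go through the single positions in order of increasing length of the
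  runs of their selected ends. Suppose that we have reached $i$, and that its
  selected end is the right one, with run $[i,j]$. By (C), the letters
  $a_{i+1},\dots,a_j$ are already known. Hence so is
  $g=M_{a_{i+1}\cdots a_j}(\theta)$. After translating $o_i$ to $o$, the points
  $o_{i-1}$, $o_j$ and $o_{j+1}$ in the tree of $L$ become
  $$
  M_{-a_i}\,o,\qquad go,\qquad gM_{a_{j+1}}(\theta)\,o.
  $$
  If position $j+1$ is special, then $a_{j+1}$ is known from the pattern, and
  \eqref{return} and Lemma~\ref{rigid}i) determine $a_i$. If it is regular,
  apply Lemma~\ref{rigid}ii) with $a=-a_i$ and $b=a_{j+1}$. The first two
  conditions are \eqref{return}, and the third holds because an outer end of
  a single position is not a mirror. So there are at most four choices for
  $a_i$, and at most $4^n$ for all the single letters.

  \smallskip
  The word is now determined. Multiplying the four counts, the number of
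  degenerate words of length $n$ is at most
  $$
  3kn\cdot432^n\cdot(2k)^{n_1/2}\cdot O(n^8)\,(2k)^{n_2/2+2}\cdot4^n
  \le C_0^n(2k)^{n/2+3}
  $$
  for a suitable absolute constant $C_0$.
\end{proof}

\end{document}
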